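# Fault-Tolerant Additive Spanners and Subset Preservers of Nearly Optimal Size

Claude

*Autonomous unpublished manuscript*

**Abstract.** We ask how many edges of an undirected unweighted $n$-vertex graph must be kept in order to preserve distances, exactly or with additive error, after any $f$ edges fail. For a single pair of vertices, for a terminal set, and for additive spanners, the known upper and lower bounds were exponentially far apart in their dependence on $f$. We determine the exponent in each case up to a lower-order term.

For every fixed $N\ge2$, we show that $\widetilde O(\sigma^{1/N}n^{2-1/N})$ edges preserve all distances among $\sigma$ terminals under $2N-1$ faults, while $\Omega(\sigma^{1/N}n^{2-1/N})$ edges are necessary under $2N$ faults. This settles the single-pair and subset problems up to one fault and logarithmic factors. For even $\beta\ge2$ and fixed $f\ge2\beta$, the optimal size of an $f$-fault-tolerant $+\beta$ spanner is $n^{2-1/(f/\beta+O(1))}$. Finally, for unrestricted $f$, we construct in polynomial time spanners with $\widetilde O(fn^{2-1/N})$ edges and error $f/(N-3/2)+\varepsilon f+6$.

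## 1 Introduction

**Background and motivation.** A fault-tolerant BFS (FT-BFS) structure is a subgraph that preserves the distances from a source after a bounded number of edge failures. Its optimal size is $\Theta(n^{3/2})$ for one failure [PP13] and $\Theta(n^{5/3})$ for two [Par15]; see [GK17] for several sources. For $f$ failures and $\sigma$ sources, Parter [Par15] proved a lower bound of $\Omega(\sigma^{1/(f+1)}n^{2-1/(f+1)})$. A main motivation given there for studying exact structures is their use in building approximate ones, and additive spanners in particular.

Bodwin, Grandoni, Parter and Vassilevska Williams [BGPV17] took up this program for general $f$. They singled out the most basic question in it: how many edges are needed to preserve the distance of *one pair* of vertices? They also asked how size trades off against additive error. They constructed sourcewise preservers with $\widetilde O(\sigma^{1/2^f}n^{2-1/2^f})$ edges and $+2$ spanners with $\widetilde O(n^{2-1/(2^f+1)})$ edges. They also showed that size $O(n^{2-\varepsilon})$ forces error $\Omega(\varepsilon f)$, even for one pair.

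Bodwin and Parter [BP21] saved one fault for subset preservers and for $+4$ spanners. At the other end of the range, error $\Theta(f)$ is achievable with $O(fn^{4/3})$ edges [BCP12, BGG+15].

Thus, when $f$ is large compared with the error, the saving in the exponent was only known to lie between $2^{-\Theta(f)}$ and $O(1/f)$. Better sourcewise bounds do not by themselves close this gap. The natural reduction cuts a replacement path in two and protects each half from its own endpoint. However, Bodwin and Wang [BW23] found paths on which, wherever the cut is made, one half still needs $f-1$ faults.

**Contributions.** Let $S\subseteq V$ be a set of $\sigma\ge1$ terminals. The *demands of type* $t=0,1,2$ are $V\times V$, $S\times V$ and $S\times S$, respectively. So $t$ counts the endpoints that must be terminals, and for $t=0$ we take $\sigma=1$. A subgraph $H\subseteq G$ is an *$(f,\beta)$-structure of type $t$* if

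$$\operatorname{dist}(u,v,H\setminus F)\le \operatorname{dist}(u,v,G\setminus F)+\beta$$

for every demand $(u,v)$ and every set $F$ of at most $f$ edges.

**Theorem 1.1 (Upper bound).** *Fix integers $N\ge2$, $f\ge0$, $t\in\{0,1,2\}$ and an even $\beta\ge0$ such that*
$$f<(\beta+t)N-3\beta/2 .$$
*Every undirected unweighted graph has an $(f,\beta)$-structure of type $t$ with $\widetilde O(\sigma^{1/N}n^{2-1/N})$ edges. It can be constructed in randomized polynomial time.*

**Theorem 1.2 (Lower bound).** *Fix $N\ge2$. Let $\beta\ge0$ be even, let $\beta+t>0$, and let*
$$f\ge(\beta+t)N+t-2 .$$
*There are $n$-vertex graphs with at most two terminals in which every $(f,\beta+1)$-structure of type $t$ has $\Omega\big((n/(\beta+2))^{2-1/N}\big)$ edges. For $\beta=0$, $t=2$ and any number $2\le\sigma\le n$ of terminals, there are graphs requiring $\Omega(\sigma^{1/N}n^{2-1/N})$ edges.*

For a bounded number of terminals and fixed $f\ge2(\beta+t)$, the optimal size is therefore

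$$n^{2-1/N}\qquad\text{with}\qquad N=\frac{f}{\beta+t}+O(1),$$

where the $O(1)$ is an absolute constant. The table lists the value of $N$ in the main cases. Smaller $N$ means a sparser subgraph, and a lower-bound entry applies when it is at least 2.

| Problem | Earlier upper bound | Theorem 1.1 | Theorem 1.2 |
|---|---|---|---|
| one pair or $S\times S$, exact, $f\ge2$ | $2^{f-1}$ [BP21] | $\lfloor f/2\rfloor+1$ | $\lfloor f/2\rfloor$ |
| all pairs, $+2$ | $2^f+1$ [BGPV17] | $\lceil f/2\rceil+2$ | $\lfloor f/2\rfloor+1$ |
| all pairs, $+\beta$, even $\beta\ge4$ | $2^{f-1}+1$ [BP21] | $\lfloor f/\beta+5/2\rfloor$ | $\lfloor (f+2)/\beta\rfloor$ |

The sourcewise case $t=1$, $\beta=0$ is not our focus, but there Theorem 1.1 gives the exponent of Parter's lower bound.

The construction also works when $f$ grows with $n$.

**Theorem 1.3 (Any number of faults).** *Fix $N\ge2$ and $\varepsilon>0$. For every $f\ge1$, every undirected unweighted graph has an $f$-fault-tolerant additive spanner with $\widetilde O(fn^{2-1/N})$ edges and error at most*
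$$\frac{f}{N-3/2}+\varepsilon f+6 .$$
*It can be constructed in randomized time polynomial in $n$, with exponent independent of $f$.*

By Theorem 1.2, error $f/N$ requires $\Omega((n/f)^{2-1/N})$ edges whenever $f\ge2N$.

**Techniques and proof outline.** The *excess* of a subpath is its length minus the fault-free distance between its ends. The upper bound measures subpaths by their excess rather than by the number of faults they need. It has two ingredients.

The first is a preserver for the replacement paths of excess at most $r$ from one source, with only $\widetilde O(nr)$ edges. Bilò et al. [BCC+22] introduced this object, with size $2^{O(fr)}n$. Put $\ell=n^{1/N}$. Within a budget of $\widetilde O(n^2/\ell)$ edges, we can sample one vertex in $\ell^i$ and protect it up to excess about $\ell^{i-1}$, at every scale $i$. An edge that remains unprotected is then flanked, on both sides and at every scale, by a subpath of large excess.

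The second ingredient is a parity argument that extends the restoration lemma of Afek et al. [ABKCM02]. The shortcuts of those subpaths use linearly independent sets of faults over $\mathbb F_2$. An unprotected edge therefore accounts for about $N$ faults on each side, even if individual shortcuts share faults. This avoids the obstacle of [BW23]. We bypass unprotected edges at a cost of $+2$ for about every $2N$ faults.

The lower bound joins two of Parter's trees through the layered bipartite graph that Chakraborty, Chatterjee and Choudhary [CCC21] used for directed reachability. It then places such gadgets in series, as in [BGPV17].

**Remaining gaps.** Our bounds are not exactly tight. A gap of one fault remains for subset preservers, and an additive constant in $N$ remains for spanners. The upper bounds carry polylogarithmic factors whose exponent depends on $f$ in Theorem 1.1 and on $\varepsilon$ in Theorem 1.3. The parity argument is specific to edge faults in undirected graphs.

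## 2 Notation

For a path $P$, we write $|P|$ for its length, $P[x,y]$ for a subpath, and $\mathrm{LastE}(P)$ for its last edge. Concatenation is denoted by $\circ$. Whenever $u$ and $v$ are connected in $G\setminus F$, we fix in advance an arbitrary shortest $u$–$v$ path $P_{u,v,F}$ in $G\setminus F$.

Given such a path $P=[p_0,\dots,p_L]$, an *interval* $I=[a,b]$ stands for the subpath $P[p_a,p_b]$. Its length is $|I|=b-a$, and its excess is
$$\operatorname{ex}(I)=|I|-\operatorname{dist}(p_a,p_b,G).$$
The triangle inequality gives the following.

**Observation 2.1.** *We have $0\le\operatorname{ex}(I)\le|I|$. Extending an interval by one edge increases its excess by $0$, $1$ or $2$.*

## 3 Description and Analysis of Algorithm ConsFTAdd

The algorithm has two constant parameters, $N\ge2$ and $k\ge0$. For Theorem 1.1 we take $k=f$. In Section 5, $f$ will be much larger than $k$. The basic building block is the following lemma, proved in Section 3.1.

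**Lemma 3.1.** *For every vertex $w$ and integer $r\ge1$, one can compute in polynomial time a subgraph $H(w,r)$ with $O(nr\log^k n)$ edges and the following property. For every $v$ and every $F$ with $|F|\le k$, if*
$$\operatorname{dist}(w,v,G\setminus F)\le\operatorname{dist}(w,v,G)+r,\tag{1}$$
*then $\operatorname{dist}(w,v,H(w,r)\setminus F)=\operatorname{dist}(w,v,G\setminus F)$.*

**Algorithm ConsFTAdd.** Set
$$\ell=\max\{2,\lceil(n/\sigma)^{1/N}\rceil\},\qquad \Delta=\lceil n/\ell\rceil,\qquad r_i=12\ell^{i-1}\quad(1\le i\le N).$$
A vertex is *heavy* if its degree is at least $(f+1)\Delta$. The output $H$ is built in three steps.

1. Add every edge incident to a vertex that is not heavy.
2. For $1\le i<N$, put each vertex in $R_i$ independently with probability $\min\{1,10(f+1)\ln n/\ell^i\}$. Let $R_N=S$. Add $H(w,r_i)$ for every $i$ and every $w\in R_i$.
3. Declare each vertex a *center* independently with probability $\min\{1,10\ln n/\Delta\}$. Add $H(c,r_{N-1}+2)$ for every center $c$.

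**Observation 3.2.** *With high probability, all of the following hold.*

*(a) $H$ has $O\big((f+1)\sigma^{1/N}n^{2-1/N}\log^{k+1}n\big)$ edges.*

*(b) For $i<N$ and $|F|\le f$, any $\ell^i$ consecutive vertices of any path $P_{u,v,F}$ include a vertex of $R_i$.*

*(c) Every heavy vertex is adjacent to at least $f+1$ centers.*

**Proof.** Note that $\sigma\ell^N=O(n)$. By Chernoff's bound, $|R_i|=O((f+1)n\log n/\ell^i)$ for $i<N$, and there are $O(\ell\log n)$ centers. Each $R_i$ with $i<N$ therefore contributes $O((f+1)(n^2/\ell)\log^{k+1}n)$ edges. Up to the same logarithmic factor, the terminals contribute $\sigma n\ell^{N-1}=O(n^2/\ell)$ edges and the centers contribute $\ell\cdot n\ell^{N-2}=O(n^2/\ell)$. Step 1 adds $O((f+1)n^2/\ell)$ edges. This proves (a).

In (b) there are at most $Nn^{2f+3}$ events, each failing with probability at most $n^{-10(f+1)}$. For (c), take $f+1$ disjoint groups of $\Delta$ neighbors of a heavy vertex. Each group contains no center with probability at most $n^{-10}$. ∎

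We assume (a)–(c) from now on.

### 3.1 Bounding the number of last edges

As in [PP13, Par15], it suffices to keep last edges of replacement paths. The following definition describes a family of last edges none of which can be dropped.

**Definition 3.3.** A *$k$-system* from $w$ to $v\ne w$ is a family of pairs $(P_j,F_j)$. The $P_j$ are $w$–$v$ paths with distinct last edges, and the $F_j$ are sets of at most $k$ edges. Writing $U=\bigcup_jP_j$, we require that:

- $P_j$ is a shortest $w$–$v$ path in $U\setminus F_j$;
- every shortest $w$–$v$ path in $U\setminus F_j$ ends with $\mathrm{LastE}(P_j)$.

The system has *spread* $r$ if, for every vertex $b$, the lengths $|P_j[b,v]|$ of the paths through $b$ are covered by two sets of $r$ consecutive integers.

**Observation 3.4.** *Take any subfamily of a system whose paths all pass through a vertex $y\ne v$. Let $U'$ be the union of their suffixes from $y$. Then the pairs $(P_j[y,v],F_j\cap E(U'))$ form a system from $y$ to $v$, and any bound on the spread is inherited.*

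**Proof.** Let $Q$ be a shortest $y$–$v$ path in $U'\setminus F_j$. The walk $P_j[w,y]\circ Q$ lies in $U\setminus F_j$ and has length at most $|P_j|$. It is therefore a shortest path. Hence $|Q|=|P_j[y,v]|$, and $Q$ ends with $\mathrm{LastE}(P_j)$. The claim about spread is immediate. ∎

The next proof selects extremal fault sets, an idea also used for distance oracles by Duan and Ren [DR22].

**Lemma 3.5.** *A $k$-system of spread $2^h$ has $O_k(2^h(h+1)^k)$ members.*

**Proof.** Let $g_k(2^h)$ be the maximum size of such a system. We use induction on $k$. For $k=0$, all paths are shortest in $U$ and so have the same last edge. Thus $g_0\le1$.

Let $k\ge1$. Apply the spread condition at $w$. At the cost of a factor 2, we may assume that all lengths $|P_j|$ lie in $[L,L+2^h)$ for some integer $L$.

Fix a shortest $w$–$v$ path $\pi=[z_0,\dots,z_d]$ in $U$. If $F_j$ misses $\pi$, then $\mathrm{LastE}(P_j)=\mathrm{LastE}(\pi)$. This happens for at most one index, which we set aside. For each remaining $j$, let $a_j$ be the least $a$ with $(z_a,z_{a+1})\in F_j$.

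For an integer $0\le\theta<2^h$, consider the remaining indices $j$ with $|P_j|\ge L+\theta$. If there are any, choose one that maximizes $a_j$ and call it the *leader* of $\theta$. There are at most $2^h$ leaders. It remains to count the other indices, which we call *ordinary*.

*Catching an index.* Let $j$ be ordinary, let $0\le\theta\le|P_j|-L$, and let $i$ be the leader of $\theta$. Then $a_j\le a_i$. Let $z$ be the last vertex of $P_j$ that lies on $\pi[z_0,z_{a_i}]$, and put
$$Q=\pi[w,z]\circ P_j[z,v].$$
The prefix $\pi[w,z]$ avoids $F_i$, and $|Q|\le|P_j|$. We say that $\theta$ *catches* $j$ if $P_j[z,v]$ contains an edge of $F_i$.

If $\theta$ does not catch $j$, then $Q$ lies in $U\setminus F_i$ and does not end with $\mathrm{LastE}(P_i)$. Hence
$$L+\theta\le|P_i|<|Q|\le|P_j|.\tag{2}$$
In particular, $\theta=|P_j|-L$ always catches $j$.

*Grouping.* For $0\le\nu\le h$, let $\theta_\nu(j)$ be $|P_j|-L$ rounded down to a multiple of $2^\nu$. Take the largest $\nu$ such that $\theta=\theta_\nu(j)$ catches $j$. Let $i$ and $z$ be as above for this $\theta$. Choose an edge of $F_i$ on $P_j[z,v]$, and let $y$ be its later endpoint along $P_j$. Group the ordinary indices by the triple $(\nu,\theta,y)$.

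For each $\nu$ there are at most $2^{h-\nu}$ values of $\theta$. For each $\theta$ there are at most $2k$ values of $y$. A group with $y=v$ has at most $k$ members, since their last edges are distinct edges of $F_i$.

Consider a group with $y\ne v$. Its suffixes $P_j[y,v]$ avoid all the vertices $z_0,\dots,z_{a_i}$. Since $a_j\le a_i$, the fault $(z_{a_j},z_{a_j+1})\in F_j$ is absent from the union of these suffixes. By Observation 3.4, they form a $(k-1)$-system.

*The spread of a group.* We claim that this system has spread $2^{\nu+1}$. If $\nu=h$, this is inherited. Otherwise $\theta'=\theta_{\nu+1}(j)$ is the same for all members $j$ of the group, and it catches none of them. Let $i'$ be its leader, and define
$$\delta_1(b)=\operatorname{dist}(w,b,U),\qquad \delta_2(b)=\operatorname{dist}(w,b,U\setminus F_{i'}).$$
Fix a member $j$, and let $z'$ and $Q'$ be the vertex and path defined above for $\theta'$. Let $b$ be a vertex of $P_j$.

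If $b$ precedes $z'$, then $\delta_1(z')\le\delta_1(b)+|P_j[b,z']|$. With (2), this gives
$$L+\theta'\le|Q'|\le\delta_1(b)+|P_j[b,v]|\le|P_j|.$$

Otherwise $b$ lies on $Q'$, which avoids $F_{i'}$. Then $\delta_2(b)\le|Q'[w,b]|\le|P_j[w,b]|$, and so
$$L+\theta'\le|P_{i'}|\le\delta_2(b)+|P_j[b,v]|\le|P_j|.$$

Also $|P_j|<L+\theta'+2^{\nu+1}$. Thus $|P_j[b,v]|$ lies in one of the two ranges $L+\theta'-\delta_1(b)+[0,2^{\nu+1})$ and $L+\theta'-\delta_2(b)+[0,2^{\nu+1})$. Neither range depends on $j$, which proves the claim.

Summing over the groups, we obtain
$$g_k(2^h)\le2\Big(1+2^h+\sum_{\nu=0}^h2^{h-\nu}\big(k+2k\,g_{k-1}(2^{\nu+1})\big)\Big)=O_k\big(2^h(h+1)^k\big).\qquad∎$$

**Proof of Lemma 3.1.** We may assume that $G$ is connected and $r\le n$. For $v\ne w$, call $F$ *relevant for $v$* if $|F|\le k$ and (1) holds. Choose an inclusion-minimal set $E_v$ of edges at $v$ such that, for every relevant $F$, some shortest $w$–$v$ path in $G\setminus F$ ends in $E_v$. It can be found in time $n^{O(k+1)}$ by enumerating fault sets and deleting edges greedily.

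By minimality, each $e\in E_v$ has a relevant set $F_e$ for which $e$ is the only edge of $E_v$ that ends a shortest path in $G\setminus F_e$. Let $P_e$ be such a path. In $\bigcup_eP_e$, the edges at $v$ are exactly those of $E_v$. Hence the pairs $(P_e,F_e)$ form a $k$-system.

For $b\in P_e$, inequality (1) and Observation 2.1 give
$$\operatorname{dist}(b,v,G)\le|P_e[b,v]|\le\operatorname{dist}(b,v,G)+r.$$
So the system has spread $r+1$, and Lemma 3.5 yields $|E_v|=O(r\log^k n)$.

Let $H(w,r)=\bigcup_vE_v$. Suppose $F$ is relevant for $v$, and let $(u,v)\in E_v$ end a shortest path in $G\setminus F$. By Observation 2.1, either $u=w$ or $F$ is relevant for $u$. The lemma follows by induction on $\operatorname{dist}(w,v,G\setminus F)$. ∎

### 3.2 A structural property of replacement paths

Fix $P=P_{u,v,F}=[p_0,\dots,p_L]$.

**Definition 3.6.** A family $\mathcal I$ of intervals is *separated* if any two members are nested or edge-disjoint, and every $I\in\mathcal I$ satisfies
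$$\operatorname{ex}(I)>2\sum_{J\in\mathcal I,\ J\subsetneq I}|J|.$$

A union of separated families that lie in pairwise edge-disjoint intervals is again separated.

**Lemma 3.7.** *Every separated family has at most $|F|$ members.*

**Proof.** For $I\in\mathcal I$, let $Q_I$ be a shortest path in $G$ between the ends of $I$. Let $Z_I=E(I)\oplus E(Q_I)$, where $\oplus$ denotes symmetric difference. Every vertex has even degree in $Z_I$, and $|Z_I|\le2|I|$.

Suppose $|\mathcal I|>|F|$. Then the vectors $Z_I\cap F\in\mathbb F_2^{F}$ are linearly dependent. So there is a nonempty $\mathcal J\subseteq\mathcal I$ for which
$$X=E(P)\oplus\bigoplus_{I\in\mathcal J}Z_I$$
contains no edge of $F$. The vertices of odd degree in $X$ are exactly $u$ and $v$. Hence $X$ contains a $u$–$v$ path, and $|X|\ge L$.

Let $\mathcal M$ consist of the maximal members of $\mathcal J$, which are edge-disjoint. Adding their sets $Z_I$ to $E(P)$ replaces each $I\in\mathcal M$ by $Q_I$. This leaves at most $L-\sum_{I\in\mathcal M}\operatorname{ex}(I)$ edges. Therefore
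$$|X|\le L-\sum_{I\in\mathcal M}\operatorname{ex}(I)+2\sum_{J\in\mathcal J\setminus\mathcal M}|J|<L,$$
a contradiction. ∎

### 3.3 Correctness

Let $|F|\le f$ and $P=P_{u,v,F}$. An interval $I$ is *tame* if there is a set $F_0\subseteq F$ with $|F_0|\le k$ and the following property: every walk in $G\setminus F_0$ between the ends of $I$, of length at most $|I|+2$, avoids all of $F$.

By extending walks along $P$, we see that the same $F_0$ works for every subinterval of $I$. If $f\le k$, every interval is tame, with $F_0=F$.

**Lemma 3.8.** *Let $I=[\alpha,\omega]$ be tame, and let $t_0$ be the number of its two ends that lie in $S$. There is an integer $m\ge0$ such that:*

*(a) $\operatorname{dist}(p_\alpha,p_\omega,H\setminus F)\le|I|+2m$;*

*(b) if $m\ge1$, then $I$ contains a separated family of $(m-1)(2N-3)+t_0N$ intervals.*

**Proof.** An *anchor* is a position $a\in I$ together with an *allowance* $r$. Its *range* is the set of $b\in I$ such that the interval between $a$ and $b$ has excess at most $r$. By Observation 2.1, the range is an interval containing $a$. We use two kinds of anchors, each with a *hub* and a *cost*.

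- A *free* anchor has $p_a\in R_i$ and allowance $r_i$. Its hub is $p_a$ and its cost is 0.
- A *paid* anchor has $p_a$ heavy and allowance $r_{N-1}$. Its hub is a center $c$ with $(p_a,c)\in E(G)\setminus F$, which exists by Observation 3.2(c). Its cost is 1.

For every $b$ in the range of an anchor at $a$, we claim that
$$\operatorname{dist}(\text{hub},p_b,H\setminus F)\le|a-b|+\text{cost}.\tag{3}$$

For a free anchor, Lemma 3.1 applied to $F_0$ gives a path of length at most $|a-b|$ in $H\setminus F_0$. It avoids $F$ by tameness. For a paid anchor,
$$\operatorname{dist}(c,p_b,G\setminus F_0)\le|a-b|+1\le\operatorname{dist}(c,p_b,G)+r_{N-1}+2.$$
So Lemma 3.1 gives a $c$–$p_b$ path of length at most $|a-b|+1$ in $H\setminus F_0$. Preceded by the edge $(p_a,c)$, it is a walk of length at most $|a-b|+2$. Hence it too avoids $F$, and (3) holds.

*Placing the paid anchors.* Call an edge of $I$ *bad* if it is neither in $H$ nor in the range of a free anchor. Both ends of a bad edge are heavy. Scan $I$ from left to right. Whenever a bad edge $(p_a,p_{a+1})$ is outside the ranges of the paid anchors placed so far, place a paid anchor at $a$. Its range includes that edge, since a single edge has excess 0. Let $a_1<\dots<a_m$ be the positions chosen.

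*Proof of (a).* Among the free anchors and these $m$ paid anchors, take a minimal set whose ranges cover the edges of $I$ outside $H$. No chosen range contains another, so we can order them with both endpoints strictly increasing.

Consider consecutive anchors at $a$ and $b$, with allowances $r$ and $r'$ and ranges $[a^-,a^+]$ and $[b^-,b^+]$. We claim that $a<b$. If instead $b\le a$, then
$$r'<\operatorname{ex}([a^-,b])\le\operatorname{ex}([a^-,a])\le r$$
and
$$r<\operatorname{ex}([a,b^+])\le\operatorname{ex}([b,b^+])\le r',$$
which is impossible.

We now travel from each hub to the next using (3). If $b^-\le a^+$, we go through the position $\max\{a,b^-\}$, which lies in $[a,b]$ and in both ranges. Otherwise we go to $p_{a^+}$, follow $P$ to $p_{b^-}$, and continue to the next hub. The edges followed along $P$ are in no chosen range, so they belong to $H$.

The stretches before the first hub and after the last are treated in the same way. The resulting walk lies in $H\setminus F$. It pays the cost of each chosen anchor twice, so its length is at most $|I|+2m$.

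*Proof of (b).* Let $(p_a,p_{a+1})$ be bad and let $1\le i<N$. Call $[a-\ell^i,a]$ and $[a,a+\ell^i]$ the *left* and *right level-$i$ intervals* of $a$. We claim that each of them, if contained in $I$, has excess greater than $10\ell^{i-1}$.

By Observation 3.2(b), the right interval contains a position $b>a$ with $p_b\in R_i$. The bad edge is outside the range of this free anchor, so $\operatorname{ex}([a,b])>r_i$. Similarly, the left interval contains a position $b\le a$ with $\operatorname{ex}([b,a+1])>r_i$. The claim follows from Observation 2.1, since $r_i-2\ge10\ell^{i-1}$.

The levels below $i$ on one side have total length at most $2\ell^{i-1}$. Hence the level intervals on one side of $a$ that lie in $I$ form a separated chain.

Next consider a gap $[a_q,a_{q+1}]$. The choice of $a_{q+1}$ gives $\operatorname{ex}([a_q,a_{q+1}+1])>r_{N-1}$. So the gap has excess, and therefore length, greater than $10\ell^{N-2}$. It contains the right intervals of $a_q$ and the left intervals of $a_{q+1}$ at levels $1,\dots,N-2$. These two chains are edge-disjoint and have total length at most $4\ell^{N-2}$. Together with the gap itself, they form a separated family of $2N-3$ intervals.

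Finally, suppose $p_\alpha\in S=R_N$. The bad edge at $a_1$ is outside the range of this free anchor, so $\operatorname{ex}([\alpha,a_1])>10\ell^{N-1}$. The interval $[\alpha,a_1]$ and the left intervals of $a_1$ at levels $1,\dots,N-1$ form a separated family of size $N$. Likewise, if $p_\omega\in S$, we obtain $N$ intervals within $[a_m,\omega]$.

These families lie in pairwise edge-disjoint intervals, and their union proves (b). ∎

**Proof of Theorem 1.1.** Run the algorithm with $k=f$. Observation 3.2(a) gives the size bound. Take a demand $(u,v)$ with $u\ne v$ and a fault set $F$ that leaves it connected. Apply Lemma 3.8 to the whole path $P_{u,v,F}$, for which $t_0\ge t$.

If $m>\beta/2$, then Lemmas 3.7 and 3.8(b) give
$$f\ge\frac\beta2(2N-3)+tN=(\beta+t)N-\frac{3\beta}2,$$
contrary to the hypothesis. Hence the error is at most $2m\le\beta$. ∎

## 4 Lower Bound for $f$-Failure Structures

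We begin with the tree of [Par15], adjusted so that all leaves have even depth.

**Lemma 4.1.** *For fixed $h\ge0$ and every $d\ge2$, there is a rooted tree $T_h$ with $O(d^{h+1})$ vertices and $d^h$ leaves, all at even depth. For each leaf $z$ there is a set $F_z$ of at most $h$ edges such that $z$ is the unique leaf closest to the root in $T_h\setminus F_z$.*

**Proof.** We also maintain that leaf depths differ by at most $2(d^h-1)$. Let $T_0$ be a single vertex.

For $h\ge1$, take a path $u_1,\dots,u_d$ rooted at $u_1$, and $d$ copies of $T_{h-1}$. Join $u_i$ to the root of copy $i$ by a new path, chosen so that this root has depth $2d+2(d-i)d^{h-1}$. The size, parity and depth bounds follow by induction.

Every leaf of copy $i$ is strictly shallower than every leaf of an earlier copy. For $z$ in copy $i$, let $F_z$ consist of its fault set within that copy, together with $(u_i,u_{i+1})$ if $i<d$. The latter edge disconnects all later copies from the root. ∎

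We build two bipartite gadgets from $T=T_{N-1}$. Each has $O(d^N)$ vertices and $\Omega(d^{2N-1})$ *special* edges. Each special edge $e$ comes with two *ports* and a fault set $F_e$. After $F_e$ fails, the shortest path between the ports is unique and uses $e$.

**The end gadget ($N-1$ faults).** Join every leaf of $T$ to every vertex of a new set $X$ of size $d^N$, as in [Par15]. These edges are special. The edge $(z,x)$, with $x\in X$, has as ports the root and $x$, and it has fault set $F_z$. A path from the root to $x$ stays in $T$ until it first reaches a leaf. So Lemma 4.1 gives the required property.

**The middle gadget ($2N$ faults).** Take two copies $T$ and $T'$ of the tree. Their roots are the ports.

- To each leaf $z$ of $T$, attach a path $z=a_{z,0},a_{z,1},\dots,a_{z,d}$.
- To each leaf $z'$ of $T'$, attach a path $b_{z',0},\dots,b_{z',d}=z'$.
- Add the special edges $(a_{z,q},b_{z',q})$ for all $z$, all $z'$ and all $1\le q\le d-1$.

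There are $d^{2N-2}(d-1)$ special edges. The graph is bipartite because all leaves have even depth.

**Lemma 4.2.** *For $e=(a_{z,q},b_{z',q})$, let*
$$F_e=F_z\cup F_{z'}\cup\{(a_{z,q},a_{z,q+1}),\,(b_{z',q-1},b_{z',q})\}.$$
*After $F_e$ fails, the shortest path between the two roots is unique and uses $e$.*

**Proof.** Define $\phi=0$ on $T$ and $\phi=d+1$ on $T'$. On the attached paths, put $\phi(a_{\cdot,j})=j$ and $\phi(b_{\cdot,j})=j+1$. Each edge changes $\phi$ by at most 1.

Split a surviving path between the roots at its first leaf of $T$ and its last leaf of $T'$. By Lemma 4.1, the outer parts have lengths at least $\operatorname{depth}(z)$ and $\operatorname{depth}(z')$. Equality requires that these leaves be $z$ and $z'$.

The middle part has length at least $d+1$, with equality only if $\phi$ increases at every step. In that case it follows the path of $z$, crosses one special edge at some index $j$, and follows the path of $z'$. The last two faults force $j\le q$ and $j\ge q$. Thus the path through $e$ is the only one that attains all three bounds. ∎

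**Proof of Theorem 1.2.** Form a chain of $\beta/2+1$ gadgets by identifying roots of consecutive gadgets. Use $2-t$ end gadgets, placed at the extremities, and $\beta/2+t-1$ middle gadgets. The $t$ extreme roots that remain are the terminals.

Suppose $H$ omits a special edge $e$ from every gadget. Fail the union of the corresponding sets $F_e$. It has at most
$$(2-t)(N-1)+2N(\beta/2+t-1)=(\beta+t)N+t-2\le f$$
edges. The two extreme ports form a demand of type $t$.

In each gadget, $H$ has lost the unique shortest path between the ports. Since the gadget is bipartite, that distance increases by at least 2. The shared roots are cut vertices, so the total error is at least $\beta+2$.

Consequently, an $(f,\beta+1)$-structure contains all special edges of some gadget. Take $d=\Theta((n/(\beta+2))^{1/N})$ and pad with isolated vertices. This proves the first bound, which is trivial when $n/(\beta+2)$ is bounded.

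For $\sigma$ terminals, use one middle gadget with $\sigma'$ copies of $T$ and $\sigma'$ copies of $T'$. Join the attached paths of all left leaves to those of all right leaves as before, and make all roots terminals. The proof of Lemma 4.2 applies unchanged to the roots of the trees containing $z$ and $z'$.

Choose $\sigma'=\Theta(\sigma)$ with $2\sigma'\le\sigma$, and $d=\Theta((n/\sigma)^{1/N})$ with $d\ge2$, so that there are at most $n$ vertices. Add isolated vertices and further terminals as needed. Every special edge is necessary, and their number is
$$(\sigma'd^{N-1})^2(d-1)=\Omega(n^2/d)=\Omega(\sigma^{1/N}n^{2-1/N}).\qquad∎$$

## 5 Spanners for an Unbounded Number of Faults

We now keep $k$ constant and let $f$ be arbitrary. We need a version of the decomposition theorem of Bodwin and Wang [BW23] that allows ties and a slack of 2. The proof uses their device of comparing a subpath with a longer neighbor.

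**Lemma 5.1.** *Let $k\ge1$ and $|F|\le f$. For some $q\le12f/k+1$, the path $P_{u,v,F}$ can be partitioned into $q$ single edges and at most $q+1$ tame intervals.*

**Proof.** Starting from $u$, repeatedly remove the shortest nonempty prefix that is not tame. Stop when the remainder is tame or empty. Let $W_1,\dots,W_q$ be the removed intervals. Each consists of a tame or empty interval followed by one edge. It remains to bound $q$.

Let $\rho(z)=\operatorname{dist}(u,z,G\setminus F)$, so that $\rho(p_a)=a$. Let $W=[a,b]$ be one of the removed intervals. Consider a $p_a$–$p_b$ walk of length at most $|W|+2$ that contains a fault. It reaches its first fault after at most $|W|+1$ surviving edges. That fault therefore has an endpoint whose $\rho$-value lies in
$$[a-|W|-1,\ b+1].$$
The faults with such an endpoint meet all these walks. Since $W$ is not tame, there are more than $k$ such faults. By considering the last fault instead, we get the same conclusion for $[a-1,\ b+|W|+1]$.

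Pair the intervals as $(W_1,W_2),(W_3,W_4),\dots$. Suppose a pair has union $[a,b]$. Apply the preceding argument to its shorter member, in the direction of the longer one. We find more than $k$ fault endpoints with $\rho$-value in $[a-1,b+1]$.

The unions are edge-disjoint and have length at least 2. So each integer lies in at most three of these enlarged ranges. There are at most $2f$ fault endpoints, which gives $\lfloor q/2\rfloor(k+1)\le6f$. ∎

**Proof of Theorem 1.3.** Run Algorithm ConsFTAdd with an arbitrary single terminal and $k=\lceil48/\varepsilon\rceil$. Add an $f$-edge-fault-tolerant multiplicative 3-spanner. This is a subgraph $H'$ satisfying
$$\operatorname{dist}(u,v,H'\setminus F)\le3\operatorname{dist}(u,v,G\setminus F)$$
for all $u,v$ and all $|F|\le f$. By [CLPR09], one with $O(fn^{3/2})$ edges can be constructed in polynomial time. The total size is $\widetilde O(fn^{2-1/N})$. The running time is polynomial with exponent independent of $f$, since only fault sets of size at most $k$ are enumerated.

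Partition $P_{u,v,F}$ by Lemma 5.1. The 3-spanner replaces each single edge with error at most 2. Lemma 3.8 replaces the $j$-th tame interval with error at most $2m_j$.

The separated families of different tame intervals together form a separated family on $P_{u,v,F}$. Lemma 3.7 therefore gives
$$(2N-3)\sum_j\max\{m_j-1,0\}\le f.$$
The total error is at most
$$\frac{2f}{2N-3}+2(q+1)+2q\ \le\ \frac{f}{N-3/2}+\frac{48f}{k}+6\ \le\ \frac{f}{N-3/2}+\varepsilon f+6.\qquad∎$$
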